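\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\flux}{flux}
\DeclareMathOperator{\vol}{vol}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\square$\medskip}
\numberwithin{equation}{section}

\begin{document}

\title{A Simplicity Theorem\\ for Volume-Preserving Diffeomorphisms of Class $C^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if $M$ is a closed connected manifold of dimension at least three with a smooth volume form, then the volume-preserving $C^1$ diffeomorphisms of $M$ with zero flux form a simple group. This extends Thurston's theorem from class $C^\infty$ to class $C^1$. Moreover, the commutator length of this group is bounded on a $C^1$ neighborhood of the identity.
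\end{abstract}

{\small\noindent{\bf Key words:} volume-preserving diffeomorphism, simple group, flux, commutator length, regularization, spectral gap.}

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n\ge3$ with a smooth volume form $\Omega$. Let $\Diff^r_\Omega(M)_0$ be the path component of the identity in the group of $C^r$ diffeomorphisms preserving $\Omega$. The classical obstruction to the simplicity of this group is the {\em flux} of a path $(f_t)$ issuing from the identity. This is the element of $H_1(M;\R)$ whose value on a closed $1$-form $\alpha$ is
\begin{equation}\label{flux}
\int_M\Big(\int_{t\mapsto f_t(x)}\alpha\Big)\,\Omega(x).
\end{equation}
For a smooth path generated by vector fields $X_t$ it is Poincar\'e dual to $\int_0^1[\iota_{X_t}\Omega]\,dt$. The flux is additive and invariant under homotopies with fixed ends. Hence the endpoints of the paths of zero flux form a normal subgroup $G^r(M)$ with abelian quotient. Thurston \cite{Th} found that for smooth maps there is no other obstruction, see \cite[Chapter 5]{Ba}:

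\begin{theorem}\label{thurston}
The group $G^\infty(M)$ is simple.
\end{theorem}

Fathi \cite{Fa} proved the corresponding statement for homeomorphisms. Neither proof applies to maps of class $C^1$. Thurston's rests on Herman's theorem for the torus, which loses derivatives, and Fathi's uses conjugations of unbounded distortion. Without a volume form, simplicity in class $C^r$, $r\ne n+1$, is due to Mather \cite{Mat}, but his method does not carry over to the conservative setting \cite[p.~24]{Ba}. In class $C^1$ there is a further difficulty: a positive continuous function need not be the Jacobian of a $C^1$ map \cite{BK,Mc}. Thus, when $\id+v$ preserves volume, there is no general way to restore this property after multiplying $v$ by a constant or by a cutoff function. To our knowledge the question has remained open in this class. We prove

\begin{theorem}\label{simple}
The group $G^1(M)$ is simple. Moreover, there are an integer $k$ and a $C^1$ neighborhood of the identity in $G^1(M)$ each element of which is a product of $k$ commutators in $G^1(M)$.
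\end{theorem}

Theorem \ref{simple} will be deduced, without the use of Theorem \ref{thurston}, from a local result in $\R^n$ (Theorem \ref{main}). That result is proved by successive approximations, in the spirit of the open mapping theorem of Graves \cite{Gr}. One step replaces a map, modulo commutators, by finitely many maps supported in balls of smaller weighted total volume. For this we cut maps between two variable scales of regularization (Section 2) and average over rotations (Section 3). The infinitely many commutators so produced are then collected into finitely many by means of a spectral gap on the sphere.

We now fix the notation. Balls are open, and $cB$ is the ball concentric with $B$ and $c$ times as large. The letter $C$ stands for constants depending only on $n$, unless a further dependence is shown. We write $fg=f\circ g$ and $[f,g]=fgf^{-1}g^{-1}$. The group of compactly supported $C^1$ diffeomorphisms of $\R^n$ with Jacobian $1$ is denoted by $\D$, and $\D(B)$ consists of those supported in $B$. The subgroup $G(B)$ consists of the elements joined to the identity by a $C^1$-continuous path in $\D$ supported in a compact subset of $B$. We call
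$$|f|=\sup_x|Df(x)-I|$$
the {\em norm} of $f$. It is invariant under conjugation by similarities. We have $1+|fg|\le(1+|f|)(1+|g|)$, and $|fg^{-1}|\le2\sup|Df-Dg|$ when $|g|\le1/2$. A $C^1$ map of norm less than $1$ is a diffeomorphism.

The following facts about smooth objects are standard.

\smallskip
(F1) A function of mean zero supported in a ball is the divergence of a vector field supported in that ball. A divergence-free field $X$ supported in a ball has a potential, that is, a primitive of $\iota_X\Omega$, supported in that ball. Both are given by linear operators which gain one derivative in every $L^2$ Sobolev space \cite{CM}.

(F2) If $\det Dg=1-\dv E>0$ and $\psi_t$ is the flow of $Y_t=E/(1-t\dv E)$, then $g\psi_1$ has Jacobian $1$ \cite{Mo}. Applying this and (F1) to $\id+t(g-\id)$, one joins any smooth $g\in\D(B)$ with $|g|\le1/2$ to the identity by a smooth isotopy in $\D(B)$. If every $C^k$ norm of $g-\id$ is $O(\lambda)$ as $\lambda\to0$, the same holds for the generating fields and their potentials.

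(F3) Multiply these potentials by the partial sums of a finite partition of unity $(\chi_i)$, and let $\Phi_i$ be the resulting time-one maps. Then $g$ is the product of the maps $\Phi_i\Phi_{i-1}^{-1}$, which have norm $O(\lambda)$ and are supported within $O(\lambda)$ of the support of $\chi_i$.

(F4) A smooth embedding of a closed ball in $\R^n$ with Jacobian $1$ extends to an element of $G(B)$ for some ball $B$. (Join it to the inclusion by rescaling and a path of affine maps, and cut off the potentials.)
\smallskip

Let us mention some related results. The symplectic counterpart of Theorem \ref{thurston} is due to Banyaga, see \cite{Ba}. Bounds for the commutator length on a $C^\infty$ neighborhood of the identity were obtained in \cite{HRT} for general diffeomorphisms and by Edtmair \cite{Ed} for Hamiltonian ones. Fathi's theorem fails in dimension two \cite{CHS}. So does our Theorem \ref{main}, because of the Calabi homomorphism. Avila \cite{Av} proved that smooth maps are dense among volume-preserving $C^1$ maps; Lemma \ref{reg} is a quantitative statement of this kind for maps near the identity.

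\section{Regularization at a variable scale}

Fix an even smooth probability density $\varphi$ supported in $B(0,1)$. Let $\rho\ge0$ be bounded and $\eps$-Lipschitz, with $\eps$ small. The equation $\tau=\int\rho(x+\tau y)\varphi(y)\,dy$ has a unique solution $\tau(x)\ge0$. It depends only on the values of $\rho$ within distance $2\rho(x)$ of $x$, it is $2\eps$-Lipschitz, and $|\tau-\rho|\le\eps\tau$. By the implicit function theorem, $\tau$ is smooth on $\{\rho>0\}$ and there
\begin{equation}\label{gauge}
|D^k\tau|\le C_k\,\eps\,\tau^{1-k},\qquad k\ge1 .
\end{equation}

\begin{lemma}\label{reg}
There exist $\eps_0>0$ and a smooth kernel $K$ supported in $B(0,1)$, whose values are linear operators on matrices and whose integral is the identity, with the following property. Let $f=\id+v\in\D$ with $|f|\le\delta\le\eps_0$, let $\omega$ be the modulus of continuity of $Df$, and put
$$u(x,s)=\int K(y)\,Dv(x+sy)\,dy .$$
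Then to every bounded $\eps$-Lipschitz function $\rho\ge0$, $\eps\le\eps_0$, there corresponds $f^\rho\in\D$ such that:

{\rm(a)} $|f^\rho(x)-f(x)|\le C\delta\rho(x)$; the point $f^\rho(x)$ depends only on the values of $f$ and $\rho$ within distance $4\rho(x)$ of $x$, and equals $x$ if $f$ is the identity there;

{\rm(b)} $|Df^\rho(x)-Df(x)|\le C\omega(4\rho(x))$;

{\rm(c)} $|Df^\rho(x)-I-u(x,\rho(x))|\le C(\eps+\delta)\delta$;

{\rm(d)} for a constant $s>0$ the map $f^s$ is smooth and $|D^k(f^s-\id)|\le C_k\delta s^{1-k}$ for $k\ge1$; the path $s\mapsto f^s$ is $C^1$-continuous on $[0,\infty)$.
\end{lemma}

\pf Put $f_y(x)=f(x+\tau(x)y)$, $\bar f=\int f_y\,\varphi(y)\,dy$, $e_y=f_y-\bar f$, and
$$E=\int\!\!\int_0^1\adj(D\bar f+tDe_y)\,e_y\,dt\,\varphi(y)\,dy$$
on $O=\{\tau>0\}$, with $E=0$ elsewhere. On $O$ we have $\det Df_y=1+y\cdot\nabla\tau$, whose mean in $y$ is $1$. By Piola's identity, $\det Df_y-\det D\bar f$ is the distributional divergence of the inner integral. Therefore $\det D\bar f=1-\dv E$ on $O$. We define $f^\rho=\bar f\psi_1$ as in (F2). We have to estimate $E$, and to show in particular that this makes sense across $\partial O$.

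Fix $x_0\in O$ and $s=\tau(x_0)$. Let $A$ be a matrix with $|A|\le2$ and $|Df-A|\le b\le2\delta$ on $B(x_0,2s)$. Write $f(z)=f(x_0)+A(z-x_0)+w(z)$, and define $\bar w$ in the same way as $\bar f$. For $x\in B(x_0,s/2)$,
\begin{align*}
D\bar f&=A+D\bar w,\qquad e_y=\tau Ay+w(x+\tau y)-\bar w,\\
De_y&=Ay\otimes\nabla\tau+Dw(x+\tau y)(I+y\otimes\nabla\tau)-D\bar w .
\end{align*}
Expand the integrand of $E$, and call $w$, $Dw$, $\bar w$, $D\bar w$ the small factors. The terms with no small factor add up to
$$\adj\big(A(I+t\,y\otimes\nabla\tau)\big)\,\tau Ay=\tau(\det A)\,y,$$
which has mean zero. In $\bar w$ and in the other terms substitute $z=x+\tau(x)y$. Then derivatives in $x$ do not fall on $w(z)$ or $Dw(z)$. So $\bar f$ and $E$ are smooth on $O$, and (\ref{gauge}) gives
\begin{equation}\label{est}
|D^k\bar w|+|D^kE|+|D^kY_t|\le C_k\,b\,s^{1-k}\quad\mbox{on }B(x_0,s/2),\qquad k\ge0 .
\end{equation}

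Take first $A=Df(x_0)$ and $b=\omega(2s)$. Since $\tau\le\mathrm{dist}(\cdot,\R^n\setminus O)$, we see that $\bar f-f$, $E$ and $Y_t$ are $C^1$ on $\R^n$ and vanish outside $O$ together with their first derivatives. Hence $\psi_t$ is a $C^1$ flow which preserves $O$, and $\psi_t=\id$, $D\psi_t=I$ outside $O$. It follows that $f^\rho$ is $C^1$ and has Jacobian $1$ everywhere. The trajectory of $x_0$ stays within $Cbs$ of $x_0$, so (a), (b) and (d) follow from (\ref{est}) and the formulas. By (b), $f^\rho$ is a diffeomorphism.

Now take $A=I$ and $b=\delta$. From (\ref{est}) with $k\le2$ and the variational equation for $D\psi_t$,
$$Df^\rho(x_0)=D(\bar f+E)(x_0)+O(\delta^2).$$
The terms of $E$ with at least two small factors, or with a small factor and a factor $\nabla\tau$, contribute $O((\eps+\delta)\delta)$ to $DE$. We compute the others from $\adj(I+H)=I+(\mathrm{tr}\,H)I-H+O(|H|^2)$. Up to the terms just discarded, $\bar f(x)+E(x)$ equals $x+V(x,\tau(x))$, where
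$$V(x,s)=\int\Big(v(x+sy)+\frac s2\big((\dv v)I-Dv\big)(x+sy)\,y\Big)\varphi(y)\,dy .$$
In the second term a derivative in $x$ can be moved onto the kernel, which then has mean zero. Thus $D_xV=u$ for a kernel $K$ as in the statement. Since $|\partial_sV|+s|\partial_su|\le C\delta$, we obtain (c) on $O$. Outside $O$ it is trivial. \qed

By (d) and (F2), there is $\delta_1>0$ such that
\begin{equation}\label{path}
f\in\D(B),\ \ |f|\le\delta_1\quad\Longrightarrow\quad f\in G(B).
\end{equation}

\noindent{\bf Remark.} In the above construction one may take for $\tau$ a small multiple of any smooth nonnegative function with compact support. Then $f$ need only be defined near that support, and it is not changed outside it. Suppose that $f\to\id$ in $C^1$, and in $C^\infty$ locally on an open set $W$. The formulas show that $\bar f-\id$ and $E$ tend to zero in $C^\infty$ locally on $W\cup\{\tau>0\}$. So the regularized map tends to the identity in $C^1$, and in $C^\infty$ locally on this larger set.
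\medskip

For $f$ and $\eps$ as in Lemma \ref{reg}, and bounded $\eps$-Lipschitz functions $0\le\rho\le\rho'$, put
$$\langle\rho,\rho'\rangle=f^\rho\,(f^{\rho'})^{-1},\qquad\mbox{so that}\qquad\langle\rho,\rho'\rangle\langle\rho',\rho''\rangle=\langle\rho,\rho''\rangle .$$
For $B=B(x_0,r)$ let $T_B(x)=\eps(r-|x-x_0|)_+$. We call $\langle\rho,\rho'\rangle$ a {\em slab of $f$ over $B$} if $\rho'\le\max(\rho,T_B)$. In this case, if $f^\rho(x)\ne f^{\rho'}(x)$, then by (a) there is $z$ with $|z-x|\le4\rho'(x)$ and $\rho(z)<\rho'(z)\le T_B(z)$. Decreasing $\eps_0$ if necessary, we get $\rho'(x)\le2\eps r$ and $x\in\frac54B$. By (a) and (b),
\begin{equation}\label{slab}
\mbox{a slab over $B(x_0,r)$ lies in $\D(B(f(x_0),2r))$ and has norm at most $C\omega(r)$.}
\end{equation}
It is trivial unless $2B$ meets the support of $f$. Note that a slab can be cut into thinner slabs any number of times while all norms stay below $C\delta$.

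\begin{lemma}\label{split}
Let $\sigma\ge0$ be $(\eps/400)$-Lipschitz with $\vol\{\sigma>0\}<\infty$, and let $\rho'\le\max(\rho,\sigma-s)$ for some $s>0$. Then $\langle\rho,\rho'\rangle$ is a finite product of slabs over balls $B_i=B(x_i,r_i)$ meeting $\{\rho<\rho'\}$, with
$$\sum r_i^n\le C\vol\{\sigma>0\}.$$
The factors form at most $C$ consecutive groups, in each of which the balls $20B_i$ are disjoint.
\end{lemma}

\pf The function $r(x)=4\sigma(x)/\eps$ is $(1/100)$-Lipschitz. Choose a maximal family of points $x_i\in\{\sigma\ge s\}$ for which the balls $B(x_i,r_i/8)$, $r_i=r(x_i)$, are disjoint. These balls lie in $\{\sigma>0\}$, so the family is finite and satisfies the estimate. If $20B_i$ meets $20B_l$, then $2/3\le r_l/r_i\le3/2$. Hence each $20B_i$ meets at most $C$ others, and the balls can be numbered so as to form the required groups.

By maximality, each $x$ with $\sigma(x)\ge s$ lies in some $\frac12B_i$, and then $T_{B_i}(x)\ge2\sigma(x_i)\ge\sigma(x)$. Therefore the functions
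$$\rho_i=\max\big(\rho,\ \min(\rho',\ \max_{l\le i}T_{B_l})\big)$$
increase from $\rho_0=\rho$ to $\rho'$, and $\langle\rho_{i-1},\rho_i\rangle$ is a slab over $B_i$. It is trivial, and can be omitted, if $B_i$ misses $\{\rho<\rho'\}$. \qed

\begin{lemma}\label{compress}
Every $g\in\D(B(0,3))$ of sufficiently small norm is a product of at most $C$ elements of $\D$ of norm at most $C|g|$, each supported in a ball of radius $1/4$ contained in $B(0,4)$. Consequently, conjugating each factor by a translation, we obtain an element of $\D(B(0,1/4))$ of norm at most $C_2|g|$, where $C_2=C_2(n)$.
\end{lemma}

\pf Take $\eps=\eps_0$ and $s=\eps_0/20$. Choose finitely many balls $B_i$ of radius $1/10$ centered in $B(0,3.3)$ such that the $\frac12B_i$ cover that ball. Let $\rho_0=0$ and $\rho_i=\min(s,\max_{l\le i}T_{B_l})$. The last of these functions equals $s$ on $B(0,3.3)$, so by (a) the corresponding regularization of $g$ is $g^s$. Thus $g$ is the product of the slabs $\langle\rho_{i-1},\rho_i\rangle$ and of $g^s$. To the slabs we apply (\ref{slab}), and to $g^s$ we apply (d), (F2) and (F3). \qed

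The next lemma selects the scales at which we cut. It is a nontangential form of the jump inequality, proved by the comparison with dyadic martingales used in \cite{JSW}.

\begin{lemma}\label{jump}
Let $h$ be a continuous matrix-valued function with compact support, let $u(x,s)=\int K(y)h(x+sy)\,dy$, and let $\lambda>0$, $0<\eps<1$. There exist bounded $\eps$-Lipschitz functions $\sigma_1\ge\sigma_2\ge\dots\ge0$ with
$$\vol\{\sigma_j>0\}\le\frac{C(\eps)\,\|h\|_2^2}{j\lambda^2}$$
such that, with $\sigma_0=\infty$, the function $u(x,\cdot)$ has oscillation at most $\lambda$ between $\sigma_j(x)$ and $\sigma_{j-1}(x)$ for all $x$ and $j\ge1$. In particular, $|u(x,\sigma_1(x))|\le\lambda$.
\end{lemma}

\pf Write $(x,s)\preceq(y,t)$ if $t-s\ge\eps|x-y|$. Let $\sigma_j(x)$ be the supremum of the $s>0$ for which there is a chain
$$(x,s)\preceq p_1\preceq q_1\preceq\dots\preceq p_j\preceq q_j,\qquad|u(p_i)-u(q_i)|>\lambda,$$
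and let $\sigma_j(x)=0$ if there is none. This function is $\eps$-Lipschitz because $\preceq$ is transitive. It is bounded because $u(\cdot,s)\to0$ uniformly as $s\to\infty$. An oscillation larger than $\lambda$ strictly between $\sigma_j(x)$ and $\sigma_{j-1}(x)$ would extend a chain of $j-1$ pairs to a chain of $j$ pairs starting above $\sigma_j(x)$. It remains to estimate the volume.

Let $E_k$ be the averaging operator over the dyadic cubes of side $2^{-k}$. Put
$$\Gamma_k(x)=\{(y,t)\succeq(x,0):2^{-k}\le t<2^{1-k}\},\qquad S_kh(x)=\sup_{\Gamma_k(x)}\big(|u-E_kh(x)|+2^{-k}|\nabla u|\big),$$
and $d_l=E_{l+1}h-E_lh$. If $l\ge k$, then $d_l$ has mean zero on the cubes of side $2^{-l}$, and the smoothness of $K$ gives $\|S_kd_l\|_2\le C(\eps)2^{k-l}\|d_l\|_2$. If $l<k$, then $d_l$ is constant on the cubes of side $2^{-l-1}$, and $S_kd_l$ vanishes except within $C(\eps)2^{-k}$ of their faces. This gives $\|S_kd_l\|_2\le C(\eps)2^{(l-k)/2}\|d_l\|_2$. By Young's inequality,
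$$\sum_k\|S_kh\|_2^2\le C(\eps)\|h\|_2^2 .$$

Consider a chain above $(x,0)$. The segments $p_iq_i$ contained in the convex set $\Gamma_k(x)$ have total length at most $C(\eps)2^{-k}$. Their number is therefore at most $C(\eps)S_kh(x)/\lambda$, and, being an integer, at most the square of this quantity. Each $\Gamma_k(x)$ contains an end of at most two other pairs. A pair with ends in two different sets $\Gamma_k(x)$, for both of which $S_kh(x)\le\lambda/3$, yields a jump larger than $\lambda/3$ of the martingale $E_kh(x)$. Let $\nu(x)$ be the largest number of such jumps over nonoverlapping intervals of indices. We have shown that
$$j\le C(\eps)\lambda^{-2}\sum_kS_kh(x)^2+\nu(x)\qquad\mbox{whenever }\sigma_j(x)>0 .$$
L\'epingle's jump inequality $\int\nu\le C\lambda^{-2}\|h\|_2^2$, see \cite{JSW}, completes the proof. \qed

\section{Averaging and summation}

We first show that, modulo commutators, $Df-I$ can be made small in $L^2$ compared with $|f|$. We need a solenoidal Lipschitz truncation, of the kind developed in \cite{BDS}.

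\begin{lemma}\label{trunc}
Let $w$ be a $C^1$ vector field supported in $B(0,5/4)$ with $|Dw|\le\delta$ and $|\dv w|\le\gamma\delta$, where $\gamma>0$ is small. Then there is a smooth divergence-free field $X$ supported in $B(0,3/2)$ with
$$\|DX\|_\infty\le C_0\delta,\qquad\|DX-Dw\|_2\le C_0\gamma\delta,\qquad C_0=C_0(n).$$
\end{lemma}

\pf After mollifying we may assume that $w$ is smooth. By (F1) there is a smooth $z$ supported in $B(0,5/4)$ with $\|Dz\|_2\le C\gamma\delta$ such that $X_0=w-z$ is divergence-free. The open set $U$ where the maximal function of $|Dz|$ exceeds $\delta$ has volume at most $C\gamma^2$. Let $\tau$ correspond to $\rho=\eps_0\,\mathrm{dist}(\cdot,\R^n\setminus U)$, and put
$$X(x)=\int\adj(I+y\otimes\nabla\tau(x))\,X_0(x+\tau(x)y)\,\varphi(y)\,dy .$$
The integrand is the Piola transform of $X_0$ by a bi-Lipschitz map, so $\dv X=0$. We have $X=X_0$ almost everywhere outside $U$. The matrix $\adj(I+y\otimes\nabla\tau)=(1+y\cdot\nabla\tau)I-y\otimes\nabla\tau$ has mean $I$. Hence $X-X_0=O(\tau)$, and $DX$ does not change when a constant is subtracted from $X_0$.

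For $x\in U$, (\ref{gauge}) and Poincar\'e's inequality now bound $|DX(x)|$ by $C$ times the mean of $|DX_0|$ over $B(x,\tau(x))$. This ball lies in a ball of comparable radius centered outside $U$, so the mean is at most $C\delta$. Thus $X$ is Lipschitz, $|DX|\le C\delta$, and
$$\|DX-Dw\|_2\le\|Dz\|_2+C\delta(\vol U)^{1/2}\le C\gamma\delta .$$
Since $\tau\le C\gamma^{2/n}$, the support is as required. It remains to mollify $X$. \qed

\begin{lemma}\label{average}
There is $C_1=C_1(n)$ with the following property. For every $\kappa>0$ there is $m$ such that, for all small $\delta$, each $f\in\D(B(0,1))$ with $|f|\le\delta$ is a product $ef_m\cdots f_1$ of elements of $\D$ of norm at most $C_1\delta$, supported in the closure of $B(0,3/2)$, and for some $R_j\in SO(n)$ the map
$$f'=e\,(R_mf_mR_m^{-1})\cdots(R_1f_1R_1^{-1})$$
satisfies $|f'|\le C_1\delta$ and $\|Df'-I\|_2\le\kappa\delta$.
\end{lemma}

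\pf Let $f=\id+v$. Consider pairs $(t,h)$, where $t\in[0,1]$ and $h\in\D$ is supported in the closure of $B(0,3/2)$. Write $(t,h)\le(t',h')$ if $t\le t'$ and
$$\|Dh'-Dh\|_\infty\le4C_0\delta(t'-t),\qquad\|Dh'-Dh-(t'-t)Dv\|_2\le C'\delta^2(t'-t),$$
where $C'=C'(n)$ is large. This is a partial order. Among the pairs above $(0,\id)$, every chain has an upper bound, namely its limit.

Let $(t,h)\ge(0,\id)$ with $t<1$, and put $w=v\circ h^{-1}$. Since $\det Df=1$ and $|h|\le4C_0\delta$, we have $|Dw|\le2\delta$ and $|\dv w|\le C\delta^2$, and $w$ is supported in $B(0,5/4)$. Take $X$ from Lemma \ref{trunc}. The derivative of $D(\exp(sX)h)$ at $s=0$ exists uniformly and equals
$$(DX\circ h)\,Dh=Dv+\big((DX-Dw)\circ h\big)Dh .$$
It is bounded by $3C_0\delta$ and is within $C\delta^2$ of $Dv$ in $L^2$. Hence, if $C'$ is large enough, $(t,h)\le(t+s,\exp(sX)h)$ for small $s>0$. By Zorn's lemma, applied successively to the pairs with $t\le j/m$, there is an increasing sequence $(j/m,h_j)$, $0\le j\le m$, with $h_0=\id$. Put $f_j=h_jh_{j-1}^{-1}=\id+v_j$ and $e=fh_m^{-1}$. Then
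$$|f_j|\le C\delta/m,\qquad|\dv v_j|\le C\delta^2/m^2,\qquad|e|\le C\delta,\qquad\|De-I\|_2\le C\delta^2 .$$

Let $\bar v_j$ be the mean of $Rv_jR^{-1}$ over $SO(n)$. Because $n\ge3$, it is radial: $\bar v_j(x)=a(|x|)x$. Its divergence $d=na+ra'$ is $O(\delta^2/m^2)$, and $a(r)=r^{-n}\int_0^rd(s)s^{n-1}ds$. Therefore $|D\bar v_j|\le C\delta^2/m^2$.

Choose the $R_j$ independently with Haar distribution, and put $g_j=R_jf_jR_j^{-1}$. For fixed $x$ let $\xi_j=Dg_j(g_{j-1}\cdots g_1(x))-I$. Then $|\xi_j|\le C\delta/m$. The conditional mean of $\xi_j$ given $R_1,\dots,R_{j-1}$ is a value of $D\bar v_j$, and
$$D(g_m\cdots g_1)(x)-I=\sum_j\xi_j+O(\delta^2).$$
By the orthogonality of martingale differences, the mean square of this matrix is at most $C(\delta^2/m+\delta^4)$. Integrating in $x$, we find rotations for which $\|Df'-I\|_2\le C(m^{-1/2}+\delta)\delta$. The bound $|f'|\le C\delta$ holds for every choice and every $m$. \qed

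We turn to the summation of infinitely many relations. The following lemma moves nested sets to disjoint positions with a fixed finite supply of rotations. Its proof adapts the on-line matching argument of Feldman, Friedman and Pippenger \cite{FFP} to balls of different sizes. A spectral gap and matchings were combined for equidecompositions in \cite{GMP}. The root of a tree is denoted by $o$.

\begin{lemma}\label{spread}
There exist $\theta_0>0$ and $g_1,\dots,g_m\in SO(n+1)$ with the following property. Let the nodes $\alpha$ of a rooted tree carry sets $S_\alpha\subset S^n$ and integer powers $\ell_\alpha\ge\mathrm{diam}\,S_\alpha$ of $2$, with $\sum\ell_\alpha^n\le\theta_0$. Suppose that $S_\beta\subset S_\alpha$ and $\ell_\beta\le\ell_\alpha$ for the children $\beta$ of $\alpha$, and that these children form a first and a second class, in each of which the $S_\beta$ are disjoint. Then there are rotations $\gamma_\alpha$, with $\gamma_o=\id$ and $\gamma_\beta\in\{g_1\gamma_\alpha,\dots,g_m\gamma_\alpha\}$ for the children $\beta$ of $\alpha$, such that all the sets $\gamma_\alpha S_\alpha$ are pairwise disjoint.
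\end{lemma}

\pf Let $\mu$ be the normalized measure on $S^n$. By the theorem of Margulis, Sullivan and Drinfeld \cite{Mar,Su,Dr}, for every $\lambda>0$ there are rotations $g_1,\dots,g_m$ such that the operator $F\mapsto m^{-1}\sum F\circ g_i$ has norm at most $\lambda$ on the functions of mean zero in $L^2(\mu)$. Let $Z^\#$ be the set of $x$ such that $g_ix\in Z$ for at least $m/2$ indices. By Chebyshev's inequality,
\begin{equation}\label{exp}
\mu(Z^\#)\le16\lambda^2\mu(Z)\qquad\mbox{if }\mu(Z)\le1/4 .
\end{equation}
The constants below do not depend on $\lambda$ or $m$, and we take $\lambda$ and $\theta_0$ small.

For each dyadic $\ell\le1$ fix a maximal $\ell$-separated subset of $S^n$. For $x$ in this set, call $B(x,2\ell)$ a {\em cell} of size $\ell$, with {\em core} $B(x,\ell/2)$, and call $B(x,3\ell)$ a {\em slot} of size $\ell$. A set of diameter at most $\ell$ lies in a cell of size $\ell$. A slot meets at most $\Delta=\Delta(n)$ other slots of its size. For each cell and each $i$ choose a slot of the same size with center within $\ell$ of $g_ix$, and call it the $i$-th slot of the cell. It contains $g_iB(x,2\ell)$ and lies in $B(g_ix,4\ell)$.

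We treat the nodes in order of nonincreasing size, parents before children. Along the way some slots become {\em taken} and some cells become {\em reserved}. A reserved cell owns two of its slots, which are taken, and all owned slots are pairwise disjoint. A cell is {\em covered} if it lies in a reserved cell. An index $i$ is {\em free} for $B(x,2\ell)$ if $B(g_ix,4\ell)$ meets no taken slot, and the cell is {\em safe} if at least $m/2$ indices are free. We maintain the condition
\begin{equation}\label{inv}
\mbox{every cell of the current size is covered or safe.}
\end{equation}
It persists when the size is halved, since each new center is within $\ell$ of an old one. Let $Z$ be the union of the balls $B(p,8\ell')$ over all taken slots $B(p,3\ell')$. The core of an unsafe cell of the current size lies in $Z^\#$. At the start we take one slot of size $\ell_o$ containing $S_o$. By (\ref{exp}), all cells of that size are then safe.

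Let $\beta$ be the next node and $\alpha$ its parent. Choose a cell of size $\ell=\ell_\beta$ containing $\gamma_\alpha S_\beta$. If it is not covered, we proceed as follows. Start a list $\mathcal A$ with this cell. Assign to each cell of $\mathcal A$ exactly $4\Delta$ of its slots, with indices that were free before the present step, no slot being assigned twice. Declare these slots taken. If some uncovered cell of size $\ell$ outside $\mathcal A$ is now unsafe, add it to $\mathcal A$ and renew the assignment in such a way that the slots assigned before remain assigned, possibly to other cells. Repeat until there is no such cell. Note that by (\ref{inv}) all cells of $\mathcal A$ were safe before the step.

To see that this can be done, let $W$ be the sum of the $n$-th powers of the sizes of all cells listed so far, in this step and the earlier ones. We claim that always $W\le2\theta_0$. The cells that start the lists contribute at most $\theta_0$. By induction $\mu(Z)\le C\theta_0$. The other listed cells have their cores in $Z^\#$. These cores are disjoint: this is clear for equal sizes, and a smaller cell not contained in $B(x,2\ell)$ has its center at distance at least $\ell$ from $x$. By (\ref{exp}), these cells contribute at most $C\lambda^2\theta_0\le\theta_0$, which proves the claim.

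Now suppose that some $k$ cells of $\mathcal A$ have together fewer than $4\Delta k$ admissible slots, and let $Z'$ be the union of these slots. Then $\mu(Z')\le Ck\ell^n\le C\theta_0$, and the $k$ cores lie in $(Z')^\#$. This contradicts (\ref{exp}). Thus Hall's condition holds, and the assignment can be enlarged along augmenting paths, which keeps assigned slots assigned.

When the list is complete, divide the slots of each of its cells into two groups of $2\Delta$. We use Haxell's theorem \cite{Ha}: if the vertices of a graph of maximal degree at most $\Delta$ are partitioned into sets of at least $2\Delta$ elements, then one can pick one vertex from each set so that no two are adjacent. It gives one slot from each group, all pairwise disjoint. They also miss the slots taken in earlier steps. We reserve the cells of $\mathcal A$ with these slots, and (\ref{inv}) holds again.

In all cases $\gamma_\alpha S_\beta$ now lies in a reserved cell. Put $\gamma_\beta=g_i\gamma_\alpha$, where $i$ is the index of the first or the second slot owned by that cell, according to the class of $\beta$. Sets sent to different slots are disjoint. Two sets sent to the same slot are images under the same rotation of sets $\gamma_\alpha S_\beta$ and $\gamma_{\alpha'}S_{\beta'}$ of the same class. These are disjoint, by hypothesis if $\alpha=\alpha'$ and by induction otherwise. \qed

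The next lemma is a version of the telescoping infinite product used by Fathi \cite{Fa}.

\begin{lemma}\label{sum}
There exist $\theta>0$, $R_0$ and $N_0$, depending only on $n$, with the following property. Let the nodes of a locally finite rooted tree carry balls $B_\alpha$ of radius $r_\alpha$, with $B_o$ centered at $0$, and maps $f_\alpha,a_\alpha,b_\alpha\in\D(B_\alpha)$. Suppose that:

{\rm(i)} the balls of the children of $\alpha$ lie in $B_\alpha$, and the children form two classes, possibly empty, in each of which the balls are disjoint;

{\rm(ii)} $f_\alpha=[a_\alpha,b_\alpha]P_\alpha Q_\alpha$, where $P_\alpha$ and $Q_\alpha$ are the products of the $f_\beta$ over the two classes;

{\rm(iii)} $\sum r_\alpha^n\le\theta$, and the norms of $f_\alpha,a_\alpha,b_\alpha$ are at most $\theta$ and tend to zero as $\alpha$ leaves every finite set.

\noindent Then $f_o$ is a product of $N_0$ commutators in $G(B(0,R_0))$.
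\end{lemma}

\pf Fix finitely many smooth charts $\zeta_c:U_c\to\R^n$ of $S^n$ that preserve the volume forms and have disjoint bounded images. Fix compact sets $K_c\subset U_c$ whose interiors cover $S^n$, with $0$ interior to $\zeta_1(K_1)$. For small $\theta$, Lemma \ref{spread} applies to $S_\alpha=\zeta_1^{-1}(B_\alpha)$, and each $\gamma_\alpha S_\alpha$ lies in some $K_{c(\alpha)}$, with $c(o)=1$. The embeddings
$$j_\alpha=\zeta_{c(\alpha)}\gamma_\alpha\zeta_1^{-1}:B_\alpha\to\R^n$$
have disjoint images and, together with their inverses, uniformly bounded $C^2$ norms. Also $j_o=\id$. Conjugation by $j_\alpha$ multiplies norms by at most $C$. Hence the product of the maps $j_\alpha f_\alpha j_\alpha^{-1}$ over all nodes converges in $C^1$ to a map $F\in\D$ with $|F|\le C\theta$. Define $a,b,P,Q$ in the same way. By (ii), $F=[a,b]PQ$.

If $\beta$ is a child of $\alpha$, then $j_\beta=\zeta_{c'}g_i\zeta_c^{-1}j_\alpha$ on $B_\beta$, where $c=c(\alpha)$ and $c'=c(\beta)$. The set $j_\alpha(B_\beta)$ lies in the compact set $\zeta_c(K_c\cap g_i^{-1}K_{c'})$. Cover these compact sets, once and for all, by finitely many small balls and apply (F4). We obtain a fixed finite family of maps in some $G(B(0,R_0))$ such that, for small $\theta$, we always have $j_\beta=hj_\alpha$ on $B_\beta$ with $h$ in the family.

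Sort the nodes $\beta\ne o$ into finitely many types $t$ according to their class and the map $h=h_t$. Let $W_t$ be the product of the disjointly supported maps $j_\alpha f_\beta j_\alpha^{-1}$ over the nodes of type $t$. Listing the types of the first class first, we have
$$PQ=\prod_tW_t,\qquad F=f_o\prod_th_tW_th_t^{-1}.$$
Therefore $f_o=[a,b]\,\big(\prod W_t\big)\big(\prod h_tW_th_t^{-1}\big)^{-1}$, which is a product of a bounded number of commutators. By (\ref{path}), $a$, $b$ and the $W_t$ belong to $G(B(0,R_0))$ when $R_0$ is large and $\theta$ is small. \qed

\section{The commutator theorem}

We can now prove the main result.

\begin{theorem}\label{main}
For every $n\ge3$ there exist $\delta_0>0$, $R$ and $N_0$ such that, for any ball $B\subset\R^n$, each $f\in\D(B)$ with $|f|\le\delta_0$ is a product of $N_0$ commutators in $G(RB)$.
\end{theorem}

\pf Take $C_1$ and $C_2$ from Lemmas \ref{average} and \ref{compress}, and put $\eta=1/(16C_2)$. Fix $\eps\le\eps_0$ so small that, for all small $\delta$ and all maps of norm at most $C_1\delta$, the error in Lemma \ref{reg}(c) is at most $\eta\delta$. For such maps,
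\begin{equation}\label{norm}
|\langle\rho,\rho'\rangle|\le2\sup_x|u(x,\rho(x))-u(x,\rho'(x))|+4\eta\delta .
\end{equation}
Further constants $N$, $\kappa$, $L$, $q$ and $\delta_0$ will be chosen in this order. They depend only on $n$.

A {\em piece} is a triple $(g,D,\delta)$, where $D$ is a ball of some radius $r$, $g\in\D(D)$ and $0<\delta\le\delta_0$, of one of two kinds:

\smallskip
{\em First kind:} $|g|\le\delta$. The weight of the piece is $r^n$.

{\em Second kind:} $g$ is a slab over $B(x_0,r/2)$ of a map $f'$ with $|f'|\le C_1\delta$, and $D=B(f'(x_0),r)$. The weight is $4Nr^n$.
\smallskip

\noindent A {\em layer} is a finite product of the maps of pieces $(g_i,D_i,\delta_i)$ for which the balls $5D_i$ are disjoint. Each of the groups in Lemma \ref{split} is a layer. A {\em rearrangement}, relative to $D$ and $\delta$, is the following operation. We write a map as a product of at most $L$ elements of $\D(4D)$ of norm at most $L\delta$, and conjugate each factor by a translation or by a rotation about the center of $D$, keeping it in $\D(4D)$.

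\medskip
\noindent{\bf Claim.} {\sl The map of any piece $(g,D,\delta)$ is transformed by at most two rearrangements into a product of at most $L$ layers. The pieces in these layers, called its successors, have radii at most $r/4$, centers in $2D$, and together at most half its weight. Their parameter is $\delta/2$ for the first kind and $\delta$ for the second.}
\medskip

Consider first a piece of the second kind, a slab $g=\langle\rho,\rho'\rangle$ of $f'$ over $B'=B(x_0,r/2)$. Let $\chi$ be a cutoff function equal to $1$ on $2B'$ and supported in $3B'$. Apply Lemma \ref{jump} to $h=\chi\,(Df'-I)$, with $\lambda=\eta\delta$ and Lipschitz constant $\eps/400$. For $x\in B'$ and heights up to $r/2$, the function $u$ of that lemma is the one in (\ref{norm}). Since it is uniformly continuous, there is $s>0$ such that it varies by at most $\eta\delta$ on vertical segments of length $s$. Put $\rho_0=\rho'$ and
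$$\rho_j=\max(\rho,\min(\rho',\sigma_j))\quad(0<j<N),\qquad\rho_N=\max(\rho,\min(\rho',\sigma_N-s)).$$
Then
$$g=\langle\rho,\rho_N\rangle\,\langle\rho_N,\rho_{N-1}\rangle\cdots\langle\rho_1,\rho_0\rangle .$$
The last $N$ factors are slabs over $B'$, and by (\ref{norm}) they have norm at most $8\eta\delta$. Lemma \ref{compress}, rescaled to $D$, turns each of them into a map of norm at most $\delta/2$ supported in $\frac14D$. This is a piece of the first kind, and it forms a layer by itself.

To the first factor we apply Lemma \ref{split} with $\sigma=\sigma_N$. Since $\vol\{\sigma_N>0\}\le C(\eps)r^n/N$, we can fix $N$ so that the resulting pieces of the second kind satisfy $\sum(2r_i)^n\le(r/4)^n$. The balls $B_i$ meet $B'$, so the centers $f'(x_i)$ lie in $2D$. The total weight is at most $5N(r/4)^n\le2Nr^n$, as required.

Now consider a piece of the first kind. We may assume that $D=B(0,1)$. Lemma \ref{average} rearranges $g$ into a map $f'$ with $|f'|\le C_1\delta$ and $\|Df'-I\|_2\le\kappa\delta$. Apply Lemma \ref{jump} to $h=Df'-I$, with $\lambda$ and the Lipschitz constant as before. We get $\vol\{\sigma_1>0\}\le C(\eps)\kappa^2$, and hence $\sigma_1$ is uniformly small when $\kappa$ is. Choose $s$ as before, put $\rho=(\sigma_1-s)_+$, and write
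$$f'=\langle0,\rho\rangle\,(f')^\rho .$$
The map $(f')^\rho$ is supported in $B(0,3)$ and has norm at most $3\eta\delta$. Lemma \ref{compress} turns it into a piece of the first kind with ball $\frac14D$ and parameter $\delta/2$. To $\langle0,\rho\rangle$ we apply Lemma \ref{split} and omit the trivial factors. We fix $\kappa$ so that $\sum(2r_i)^n\le4^{-n}/N$. Each $2B_i$ meets the support of $f'$, so the centers lie in $2D$. The total weight is at most $5\cdot4^{-n}\le1/2$.

In both cases the numbers of factors and of layers, and the ratios of the norms of the factors to $\delta$, are bounded in terms of $n$. This determines $L$ and proves the claim.

Start with the piece $(f,B,\delta_0)$ and apply the claim repeatedly. Whenever a successor $(g,D,\delta)$ of the second kind has $|g|\le\delta/2$, regard it as a piece of the first kind with parameter $\delta/2$; this only lowers its weight. If $r_0$ is the radius of $B$, the pieces of generation $j$ are finite in number and have total weight at most $2^{-j}r_0^n$. Consecutive pieces of the second kind in a line of descent are slabs of one and the same map $f'$, and their radii decrease geometrically. By (\ref{slab}) and the uniform continuity of $Df'$, such a line has length bounded in terms of $f'$ and $\delta$. By induction, each value of the parameter occurs for only finitely many pieces.

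It remains to put these relations in the form required by Lemma \ref{sum}. Consider a piece $(g,D,\delta)$ of generation $j$. Each isometry in its rearrangements is the time-one map of an affine divergence-free field, whose flow keeps the support of the corresponding factor in $4D$. Cutting off a potential, we get a divergence-free field $X$ supported in $5D$ which agrees with it on $4D$ and has $|DX|\le C$. We carry out the conjugation in $q+j$ steps, by $a=\exp(X/(q+j))$. One step replaces a product $ApA'$ by $Aapa^{-1}A'$, and
$$ApA'=[ApA^{-1},AaA^{-1}]\cdot Aapa^{-1}A' .$$
The entries of this commutator have norm at most $C(\delta+1/(q+j))$, and all the intermediate products have norm at most $C\delta$.

We replace the piece by a chain of at most $C(q+j)$ nodes, all with the ball $5D$. First come the intermediate products, beginning with $g$; each has the next node as its only child. They lead to a product of layers $\Lambda_1\cdots\Lambda_k$. Then come the nodes $\Lambda_i\cdots\Lambda_k$, $1\le i\le k$, with trivial commutator. The children of the first class of such a node are the initial nodes of the pieces in $\Lambda_i$. For $i<k$ its child of the second class is $\Lambda_{i+1}\cdots\Lambda_k$. The ball $D_i$ of a successor satisfies $5D_i\subset5D$, so (i) and (ii) of Lemma \ref{sum} hold. The norms tend to zero, and they are at most $\theta$ if $q$ is large and $\delta_0$ is small. Finally,
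$$\sum r_\alpha^n\le C\sum_{j\ge0}(q+j)2^{-j}r_0^n .$$
The statement of the theorem is invariant under similarities. So we may assume that $B=B(0,r_0)$, with $r_0=r_0(n)$ so small that this sum is at most $\theta$. Lemma \ref{sum} gives the conclusion with $R=R_0/r_0$. \qed

\noindent{\bf Proof of Theorem \ref{simple}.} Fix a Riemannian metric with volume form $\Omega$. Fix also a linear map $z\mapsto X_z$ from $H_1(M;\R)$ to smooth divergence-free fields such that the flow of $X_z$ up to time one has flux $z$. Let $(f_t)$ be a path of zero flux, and let $z(t)$ be the flux of its restriction to $[0,t]$. Then
\begin{equation}\label{correct}
t\mapsto\exp(-X_{z(t)})f_t
\end{equation}
is a path in $G^1(M)$ with the same ends. Thus $G^1(M)$ is path connected, and it is generated by any neighborhood of the identity.

For a volume-preserving $f$ uniformly close to the identity, define $\flux(f)$ by (\ref{flux}), using the shortest geodesics from $x$ to $f(x)$. This is additive near the identity. It vanishes for maps supported in a small ball, since closed $1$-forms are locally exact. It also vanishes for $f\in G^1(M)$ close to the identity. Indeed, the trajectories of a path of zero flux ending at $f$, closed up by geodesics, are mutually homotopic loops. So $\flux(f)$ is a small element of the discrete image of $\vol(M)\,H_1(M;\mathbb Z)$.

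Let $U_1,\dots,U_l$ be small balls in volume-preserving charts such that the balls $V_i=R^{-1}U_i$ cover $M$. Note that $G(U_i)\subset G^1(M)$. Let $f\to\id$ in $G^1(M)$ along a sequence. Apply the Remark after Lemma \ref{reg} successively, with smooth functions $\tau_i$ supported in $V_i$ such that the sets $\{\tau_i>0\}$ cover $M$. We obtain
$$f=p_1\cdots p_l\,g,$$
where $p_i$ is supported in $V_i$, $p_i\to\id$ in $C^1$, and $g\to\id$ in $C^\infty$. Moreover $\flux(g)=0$.

Let $J_t$ be the Jacobians of the geodesic homotopy from the identity to $g$. Correct this homotopy by (F2), with $E=\nabla\Delta^{-1}(1-J_t)$, and then by (\ref{correct}). The result is a smooth isotopy to $g$ whose generating fields tend to zero in $C^\infty$ and have exact $\iota_X\Omega$. By Hodge theory they have potentials tending to zero in $C^\infty$. As in (F3), $g$ is a product of $l$ maps tending to the identity, each supported in some $V_i$. Theorem \ref{main} now shows that every $f$ in some neighborhood of the identity in $G^1(M)$ is a product of $2lN_0$ commutators, each taken in one of the groups $G(U_i)$. This proves the second assertion.

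Simplicity follows by the usual argument, see \cite{Ep}. Let $H\subset\Diff^1_\Omega(M)_0$ be a nontrivial subgroup normalized by $G^1(M)$. Since $G^1(M)$ is transitive, $H$ has no common fixed point. So every point is the center of a coordinate ball $U$ with $h(U)\cap U=\emptyset$ for some $h\in H$. For $a,b\in G(U)$ we then have $[a,b]=[[a,h],b]\in H$. Choose the $U_i$ above among these balls. Then $H$ contains a neighborhood of the identity in $G^1(M)$, and hence all of $G^1(M)$. \qed

\section{Applications}

The last paragraph of the preceding proof also determines the normal subgroups of the whole identity component. Let $\Gamma\subset H_1(M;\R)$ be the group of fluxes of loops in $\Diff^1_\Omega(M)_0$. It lies in the image of $\vol(M)\,H_1(M;\mathbb Z)$, so it is discrete.

\begin{corollary}
Every nontrivial normal subgroup of $\Diff^1_\Omega(M)_0$ contains $G^1(M)$. The group $G^1(M)$ is the commutator subgroup, and the flux identifies the abelianization with $H_1(M;\R)/\Gamma$. In particular, $\Diff^1_\Omega(M)_0$ is simple if and only if the first Betti number of $M$ is zero.
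\end{corollary}

For example, the group $\Diff^1_\Omega(S^n)_0$ is simple for every $n\ge3$. There is a similar statement for Euclidean space.

\begin{corollary}
For $n\ge3$ the group $\bigcup_BG(B)$, the identity component of the group of compactly supported volume-preserving $C^1$ diffeomorphisms of $\R^n$, is simple.
\end{corollary}

\pf As above, a nontrivial normal subgroup $H$ contains the commutators of $G(U)$ for some ball $U$. By (F4) the same is true for all translates of $U$. Each element of $G(B)$ is a product of elements of $\D(B)$ of arbitrarily small norm. By a fixed number of applications of Lemma \ref{compress}, these are products of maps of norm at most $\delta_0$ supported in translates of $R^{-1}U$. By Theorem \ref{main} they belong to $H$. \qed

Recall that a real function $q$ on a group is a homogeneous quasimorphism if $q(f^k)=kq(f)$ for all integers $k$ and $|q(fg)-q(f)-q(g)|$ is bounded by a constant $d$. The bound in Theorem \ref{simple} yields automatic continuity by a known argument, see \cite{EPP,Ed}.

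\begin{corollary}
Every homogeneous quasimorphism on $G^1(M)$ is continuous in the $C^1$ topology.
\end{corollary}

\pf The function $q$ is bounded on products of a fixed number of commutators. Hence $|q|\le c$ on a neighborhood of the identity. If $f_j\to f$, then for each $k\ge1$ the map $f_j^kf^{-k}$ eventually lies in that neighborhood. Thus $\limsup_j|q(f_j)-q(f)|\le(c+d)/k$, and we let $k\to\infty$. \qed

\end{document}
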